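\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheoremstyle{dashed}{\medskipamount}{\medskipamount}{\itshape}{}{\bfseries}{. ---}{ }{}
\theoremstyle{dashed}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\Sgl}{\mathfrak{S}}
\newcommand{\dl}{\mathfrak{d}}
\newcommand{\ogo}{\mathfrak{o}}
\newcommand{\pgo}{\mathfrak{p}}
\newcommand{\ugo}{\mathfrak{u}}
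\newcommand{\bsl}{\backslash}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Non-vanishing of triple product periods on $GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E$ be an \'etale algebra of degree at least $3$ over a number field $F$ and let $n\ge 40$.
We prove that every cuspidal automorphic representation of $GL_n(\A_E)$ whose central character is trivial on $\A_F^\times$ has a non-zero period over $GL_n(\A_F)$.
The same holds for the regularized periods of generic unitary Eisenstein series.
In particular, the central character is the only obstruction to the non-vanishing of a triple product period on $GL_n$.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{Our result}
Let $G'\subset G$ be connected reductive groups over a number field $F$ with ring of adeles $\A$.
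Zydor \cite{zydor} has regularized the integral over $G'(F)\bsl G'(\A)$ (modulo the center). He obtains a $G'(\A)$-invariant functional $\calP$ on the space $\calA(G)^{reg}$ of automorphic forms on $G$ with non-critical exponents.
The main question about $\calP$ is the distinction problem: on which automorphic representations is it non-zero?

When $G/G'$ is spherical there is a conjectural answer in terms of functoriality and special values of $L$-functions \cite{sakVen}.
It rests on the finiteness of local multiplicities.
Most reductive subgroups are not spherical, and for them this approach is not available.
The basic example is the integral of a product of three cusp forms on $GL_n$ with $n\ge3$.
We solve the distinction problem for this example, and for all its twisted forms, in large rank.

Let $E$ be an \'etale $F$-algebra of degree $d$ and put
\[
G=\Res_{E/F}GL_n,\qquad G'=GL_n .
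\]
We call an irreducible subrepresentation $\pi$ of the space of automorphic forms on $G$ \emph{unitary generic} if it has a non-zero Whittaker coefficient, its local components are unitarizable, and its exponents along all parabolic subgroups are purely imaginary.
Unitary cuspidal representations are of this kind.
So are the spaces of Eisenstein series induced, over each field factor of $E$, from pairwise non-isomorphic unitary cuspidal representations.

\begin{theo}\label{thm:main}
Suppose $d\ge3$ and $n\ge40$.
Let $\pi$ be a unitary generic automorphic representation of $GL_n(\A_E)$ whose central character is trivial on $\A^\times$.
Then $\pi\subset\calA(G)^{reg}$, and $\calP$ is non-zero on $\pi$.
\end{theo}

For cuspidal $\pi$, the functional $\calP$ is the usual convergent period
\[
\calP(\phi)=\int_{\A^\times GL_n(F)\bsl GL_n(\A)}\phi(h)\,dh .
\]
There is no local hypothesis on $\pi$, and no hypothesis on $F$ or $E$.
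The statement is false for $d\le2$, and it is false for $(d,n)=(3,2)$; see Paragraph \ref{ssec:comparison}.
The bound $40$ comes from our estimates and we do not expect it to be optimal.
We prove nothing for $3\le n\le39$.

\subsection{On the proofs}
We do not factor $\calP$ into local functionals. Instead we show that it has a factorizable leading term along a suitable sequence of vectors.
Let $N'$ and $Z'$ be the standard maximal unipotent subgroup and the center of $G'$.
We form Whittaker functions with respect to a generic character that is trivial on $N'$, and consider at each place $w$ the integral
\[
\calI_w(W)=\int_{Z'(F_w)N'(F_w)\bsl G'(F_w)}W(h)\,dh .
\]
At one auxiliary place $v$ we define operators $\phi\mapsto\phi_m$, $m\ge1$, and positive numbers $c_m$.

\begin{theo}\label{thm:limit}
Keep the hypotheses of Theorem \ref{thm:main}.
Let $v$ be a good place in the sense of Paragraph \ref{ssec:test}.
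Let $\phi\in\pi$ be unramified at $v$, with Whittaker function $\prod_wW_w$, where $W_v(1)=1$. Then
\[
\lim_{m\to\infty}c_m^{-1}\,\calP(\phi_m)=\prod_{w\ne v}\calI_w(W_w),
\]
and the product converges absolutely.
\end{theo}

We also prove that $\calI_w$ is non-zero on every unitary generic representation with the right central character, at every place (Theorem \ref{thm:local}). Theorem \ref{thm:main} follows from these two results.

The proof of Theorem \ref{thm:limit} is organized like an application of the circle method.
Put $R=q_v^m$.
The form $\phi_m$ has a peak in the cusp, where all simple roots are of size about $R^2$.
This region is the major arc, and the Euler product is the singular series.
For cuspidal $\pi$ it contributes $R^{(d-2)n^3/6+O(dn^2)}\|\phi_m\|_2$, while a fixed compact set contributes at most $R^{O(dn^2)}\|\phi_m\|_2$.
The factor $d-2$ reflects the identity $\rho_P-2\rho_{P'}=(d-2)\rho_{P'}$ for the exponent that governs the regularization in \cite{zydor}.

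The difficulty lies in the regions between the compact part and the peak. There a loss of $R^{O(n^2)}$ is not affordable.
To control them we make $\phi_m$ an eigenvector of a congruence subgroup, for the character attached to a regular nilpotent matrix $X\in M_n(E)$ with $\tr_{E/F}X=0$.
In Section \ref{sec:rigid} we construct such an $X$ that is rigid: essentially, the standard flag is the only flag over $F$ in which $X$ is in Hessenberg form.
Rigidity has three consequences. It gives the local non-vanishing (Section \ref{sec:local}). It makes the truncation operator of \cite{zydor} act trivially on $\phi_m$. It also confines $\phi_m$ to a thin set in the intermediate regions, where a Fourier expansion starting from the middle of the Dynkin diagram gives a good $L^2$ bound (Section \ref{sec:global}).
The estimates are assembled in Section \ref{sec:period}.

\subsection{Example: products of cusp forms}
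Take $E=F^3$ and $n\ge40$.
Theorem \ref{thm:main} says that if $\pi_1,\pi_2,\pi_3$ are cuspidal representations of $GL_n(\A)$ whose central characters have trivial product, then
\[
\int_{\A^\times GL_n(F)\bsl GL_n(\A)}\phi_1(h)\phi_2(h)\phi_3(h)\,dh\neq0
\]
for some $\phi_i\in\pi_i$.
For a unitary character $\omega$, let $\calS(\omega)$ be the Schwartz space of $GL_n(F)\bsl GL_n(\A)$ with central character $\omega$. It consists of the smooth functions all of whose derivatives are rapidly decreasing modulo the center.

\begin{cor}\label{cor:products}
Let $n\ge40$ and let $\pi_1,\pi_2$ be unitary cuspidal representations of $GL_n(\A)$ with central characters $\omega_1,\omega_2$.
The closed span in $\calS(\omega_1\omega_2)$ of the products $\phi_1\phi_2$, $\phi_i\in\pi_i$, contains every cusp form with central character $\omega_1\omega_2$.
\end{cor}

Periods over reductive subgroups are continuous on the Schwartz space \cite{agr,beuz2}.
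So the corollary applies to any reductive subgroup $H\subset GL_n$: if one cusp form with central character $\omega_1\omega_2$ has a non-zero $H$-period, then $\pi_1\otimes\pi_2$ has a non-zero period over the diagonal copy of $H$ in $GL_n\times GL_n$.

\subsection{Comparison with previous works}\label{ssec:comparison}
For $d=1$ the period of a cusp form vanishes.
For $d=2$ it detects a pole of the Rankin--Selberg or Asai $L$-function \cite{js,flicker}.
For $d=3$ and $n=2$ it vanishes when the central value of the triple product $L$-function does. This is part of Jacquet's conjecture, proved by Harris--Kudla \cite{harKud} and Prasad--Schulze-Pillot \cite{praSch} and refined by Ichino \cite{ichino}.
Likewise, Zagier's regularized integral of three Eisenstein series on $GL_2$ is a product of zeta values \cite{zagier}.
Theorem \ref{thm:main} shows that no such obstruction exists in large rank.

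In higher rank, invariant trilinear forms are no longer unique; see \cite{deitmar}.
The non-vanishing results known to us that apply there come from the Burger--Sarnak method \cite{burSar,prasad} or from Poincar\'e series \cite{praSch}.
They produce \emph{some} distinguished representations with prescribed local behaviour, and say nothing about a representation given in advance.
To our knowledge Theorem \ref{thm:main} was not known for any $n$.

Several ideas come from earlier work.
Brumley and Templier \cite{bruTem} discovered, in the eigenvalue aspect, that cusp forms on $GL_n$ have peaks in the cusp with an exponent cubic in $n$.
Our test vectors are translates of Howe vectors \cite{rodier,baruch}.
The description of the support of a localized vector by an element of the Lie algebra is taken from the orbit method of Nelson and Venkatesh \cite{nelVen}; see also \cite{nelson}.
The Fourier expansion in Lemma \ref{lem:cutL2} is a two-sided variant of that of Piatetski-Shapiro and Shalika \cite{shalika}.

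\section{A rigid nilpotent matrix}\label{sec:rigid}
From now on $d\ge3$ and $n\ge40$. This section is purely algebraic.

\subsection{Statement}
Let $E_0\subset E$ be the kernel of $\tr_{E/F}$.
It has dimension at least $2$, and the norm does not vanish identically on it.
So we can fix $t_1,\dots,t_{n-1}\in E_0\cap E^\times$, no two of which are proportional over $F$.
Let $X_0\in M_n(E)$ be the matrix with entries $t_i$ at the positions $(i+1,i)$ and zero elsewhere. Put
\[
\langle X,Y\rangle=\tr_{E/F}\tr(XY).
\]
The \emph{height} of the position $(j,l)$ is $l-j$.
We write $[a,b]$ for intervals of integers, $e_1,\dots,e_n$ for the standard basis of $F^n$, and $L_i=\langle e_1,\dots,e_i\rangle$.

For $X\in M_n(E)$ and $I\subset[1,n-2]$, consider the $F$-variety of flags $(V_j)_{j\in I\cup(I+1)}$ in $F^n$ with $\dim V_j=j$.
Let $\calY_I$ be its closed subscheme defined by
\[
XV_i\subset V_{i+1}\otimes_FE,\qquad i\in I.
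\]
We write $\calY_i$ for $\calY_{\{i\}}$.

\begin{prop}\label{prop:rigid}
There is an upper triangular unipotent $u_0\in GL_n(E)$ such that $X=u_0X_0u_0^{-1}$ lies in $M_n(E_0)$ and has the following properties.
\begin{enumerate}
\item There is no subspace $0\ne V\subsetneq\bar F^n$ with $XV\subset V\otimes E$.
\item If $I=[1,n-2]$, or if $I$ is a subset of $[2,n-3]$ that meets $[11,n-11]$, then $\calY_I$ is a single reduced point, the standard flag $(L_j)$.
\end{enumerate}
\end{prop}

\subsection{A space of partial solutions}
Call $X$ a \emph{Hessenberg matrix} if $X-X_0$ is upper triangular.
For such $X$ and $0\le h\le n-1$ we have
\begin{equation}\label{eq:trace}
\tr X^{h+1}=(h+1)\sum_{i=1}^{n-h}t_it_{i+1}\cdots t_{i+h-1}X_{i,i+h}+(\text{a polynomial in the entries of height}<h).
\end{equation}
Let $\calX$ be the $F$-variety of all choices of entries in $E_0$, at the heights $0,\dots,n-4$, such that $\tr X^{h+1}=0$ for $0\le h\le n-4$.

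For $h\ge1$, the ratio $t_i/t_{i+h}$ of two consecutive coefficients in \eqref{eq:trace} is not in $F$.
If $x,x'\in E^\times$ are not proportional then $xE_0+x'E_0=E$.
Hence the equation of height $h$ can be solved using any two consecutive entries of that height, whatever the other entries are.
The equation of height $0$ has values in $E_0$ and can be solved using any one diagonal entry.
It follows that $\calX$ is an affine space over $F$, and also that
\begin{equation}\label{eq:onto}
\parbox{0.85\textwidth}{the entries of height $\ge0$ in the upper left $(n-3)\times(n-3)$ block can be prescribed arbitrarily in $E_0\otimes\bar F$ for a point of $\calX(\bar F)$. The same is true of the lower right block.}
\end{equation}

\subsection{Generic conditions}
The \emph{top index} of a non-zero vector is the index of its last non-zero coordinate.
Let $\Sigma(V)$ be the set of top indices of the vectors of a subspace $V$.
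Let $X$ be Hessenberg and let $(V,V')\in\calY_i(\bar F)$. Write $\Sigma(V')=\Sigma(V)\sqcup\{x\}$.
Since $X$ raises every top index $l<n$ by one, we have $l+1\in\Sigma(V')$ for all $l\in\Sigma(V)$ with $l<n$.
So $[1,n]$ is the union of consecutive, possibly empty, intervals
\begin{equation}\label{eq:type}
C_1,\ S_1,\ \{x\},\ C_2,\ S_2,\qquad\text{with }\ \Sigma(V)=S_1\sqcup S_2 .
\end{equation}
The pair $(V,V')$ is standard if and only if $C_1=S_2=\varnothing$.

Let $X^\sharp$ be the reflection of $X$ in the antidiagonal.
Taking annihilators and reversing the order of the coordinates turns $(V,V')$ into a point of the scheme $\calY_{n-1-i}$ of $X^\sharp$. This reverses the list \eqref{eq:type}.

\begin{lem}\label{lem:generic}
There is a dense open subset of $\calX$ on which the following hold, whatever the entries of height $\ge n-3$ are.
\begin{enumerate}
\item[(a)] If $Y\in M_n(\bar F)$ and the entries of $[X,Y]$ at $(n,1)$, $(n-1,1)$, $(n,2)$ vanish, then the six entries of $Y$ of height $\le3-n$ vanish.
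\item[(b)] For $2\le a\le n-4$ there are no $v_0,v_1,v_2\in\bar F^n$ with top indices $a,a+1,a+2$ such that $Xv_0\in\langle v_0,v_1\rangle\otimes E$ and $Xv_1\in\langle v_0,v_1,v_2\rangle\otimes E$. The same is true for $X^\sharp$.
\item[(c)] For $11\le k\le n-11$, no point of $\calY_k(\bar F)$ has both $|S_1|\le1$ and $|C_2|\le1$.
\end{enumerate}
\end{lem}

\begin{proof}
As $\calX$ is irreducible, the conditions can be treated one at a time.

(a) The three entries are
\begin{gather*}
t_{n-1}Y_{n-1,1}-t_1Y_{n,2}+(X_{n,n}-X_{1,1})Y_{n,1},\\
t_{n-2}Y_{n-2,1}-t_1Y_{n-1,2}+(X_{n-1,n-1}-X_{1,1})Y_{n-1,1}+X_{n-1,n}Y_{n,1},\\
t_{n-1}Y_{n-1,2}-t_2Y_{n,3}+(X_{n,n}-X_{2,2})Y_{n,2}-X_{1,2}Y_{n,1}.
\end{gather*}
The condition is open.
There is a point of $\calX$ at which $X_{1,2}=t_1$ and the other five entries $X_{j,l}$ appearing here vanish.
At that point (a) holds, because the $t_i$ are pairwise linearly independent.

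(b) We may normalize $v_j\in e_{a+j}+L_{a-1}$, which leaves $3(a-1)$ parameters.
For fixed $v_j$, the conditions express the $2(a-1)$ entries $X_{j,a}$ and $X_{j,a+1}$, $j<a$, in terms of the other entries of the upper left block.
Each entry has $d-1\ge2$ coordinates, and $4(a-1)>3(a-1)$.
So the bad blocks are not dense, and we conclude by \eqref{eq:onto}.
For $X^\sharp$ use the lower right block.

(c) Fix the intervals \eqref{eq:type}.
Put $C=C_1\cup C_2$, $k'=|C|=n-k-1\ge10$, $S=S_2\cap[1,n-3]$ and $s=|S|\ge k-4\ge7$.
The space $V'$ has a basis
\[
v_l\in e_l+\langle e_j\mid j\in C,\ j<l\rangle,\qquad l\in\Sigma(V'),
\]
and for each $l\in S$ the space $V$ contains a vector $v_l+\lambda_lv_x$.
The conditions $X(v_l+\lambda_lv_x)\in V'\otimes E$, $l\in S$, involve only the $\lambda_l$ and the $v_{l'}$ with $l'\le n-2$.
These depend on at most $s+k'(s+3)$ parameters.
For fixed parameters, the conditions express the $k's$ entries $X_{j,l}$, $j\in C$, $l\in S$, in terms of the other entries of the upper left block.
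Since $2k's>s+k'(s+3)$, we conclude as in (b).
\end{proof}

\subsection{Proof of Proposition \ref{prop:rigid}}
Take an $F$-point of the open set of Lemma \ref{lem:generic}.
By \eqref{eq:trace} we can complete it to a nilpotent matrix $X_1$, choosing the entries of height $\ge n-3$ in $E$.
If $U\in M_n(E)$ is supported in heights $\ge n-2$, then
\[
(1+U)X_1(1+U)^{-1}=X_1+[U,X_1],
\]
and $[U,X_1]$ is supported in heights $\ge n-3$.
The map $U\mapsto\tr_{E/F}[U,X_1]$ is onto the matrices in $M_n(F)$ supported in these heights. Indeed $\langle[U,X_1],Y\rangle=\langle U,[X_1,Y]\rangle$, so its transpose is injective by (a).
For a suitable $U$, therefore, $X=X_1+[U,X_1]$ is a nilpotent Hessenberg matrix in $M_n(E_0)$ satisfying (a), (b) and (c).
Define $u_0$ by $u_0e_j=(t_1\cdots t_{j-1})^{-1}X^{j-1}e_1$. Then $X=u_0X_0u_0^{-1}$.

A subspace as in part 1 has $\Sigma(V)=[a,n]$ with $a\ge2$.
This contradicts (b) for $X$ if $a\le n-4$, and for $X^\sharp$ if $a\ge6$.

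For part 2, first let $I\subset[2,n-3]$ contain some $k\in[11,n-11]$.
By (b), every point of every $\calY_i(\bar F)$ satisfies
\begin{equation}\label{eq:AB}
|S_1|\ge2,\ |C_1|\le n-5\ \Longrightarrow\ C_1=\varnothing,\qquad
|C_2|\ge2,\ |S_2|\le n-5\ \Longrightarrow\ S_2=\varnothing .
\end{equation}
Let $(V_j)\in\calY_I(\bar F)$.
For $i=k$, one of the two implications applies by (c).
Its conclusion gives the hypothesis of the other, since $|S_1|+|S_2|=k$ and $|C_1|+|C_2|=n-k-1$.
So $V_k=L_k$ and $V_{k+1}=L_{k+1}$.
If $i\in I$ and $i<k$, then $V_{i+1}\subset L_k$. Hence $S_2=\varnothing$, $|S_1|=i\ge2$ and $|C_1|\le k$, and \eqref{eq:AB} shows that $(V_i,V_{i+1})$ is standard.
The case $i>k$ is dual.

It remains to show that for $2\le i\le n-3$ the tangent space of $\calY_i$ at the standard point is zero.
It consists of the strictly lower triangular $Y\in M_n(F)$, supported in rows $\ge i+1$ and columns $\le i+1$, such that
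\[
[X,Y]_{j,l}=0\qquad\text{for }j\ge i+2,\ l\le i .
\]
By (a) we have $Y_{n,1}=0$.
Suppose that $Y\ne0$ and let $-h$ be the smallest height of a non-zero entry.
The equations of height $-h-1$ read $t_{j-1}Y_{j-1,l}=t_lY_{j,l+1}$ with $j-1\neq l$, so they force both entries to vanish.
Every entry of $Y$ of height $-h$, other than $Y_{n,1}$, occurs in one of them. This is a contradiction.

Finally let $I=[1,n-2]$.
By the previous case, a point of $\calY_I$ over any $F$-algebra has $V_j=L_j$ for $2\le j\le n-2$.
Since $t_2$ and $t_{n-2}$ are invertible, the two remaining conditions give $V_1=L_1$ and $V_{n-1}=L_{n-1}$. \qed

\medskip
We fix $X$ and $u_0$ for the rest of the paper.

\section{Local theory}\label{sec:local}

\subsection{Generalities}
Let $B=TN$ be the upper triangular Borel subgroup of $G$, let $Z$ be the center of $G$, and let $K$ be the standard maximal compact subgroup of $G(\A)=GL_n(\A_E)$.
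A prime denotes the corresponding object for $G'$, and a subscript $w$ denotes points over $F_w$.
For $\tau\in T$ put $\alpha_i(\tau)=\tau_i/\tau_{i+1}$.
We write $|\cdot|_E$ for the module of $E_w$ or $\A_E$. The modulus character of $B'$ is $\prod_i|\alpha_i|^{i(n-i)}$. Set
\[
n_i=\min(i,n-i),\qquad \nu=\frac{n(n-1)}2,\qquad D=\sum_{i=1}^{n-1}i(n-i),\qquad \ell=2D+\nu+n-1 .
\]
Automorphic quotients of unipotent groups have volume $1$.
The measure on $Z'(\A)N'(\A)\bsl G'(\A)$ is a product of local measures, almost all of which give volume $1$ to the image of $K'_w$.

Fix a non-trivial character $\psi$ of $F\bsl\A$.
The character $\psi_N(u)=\psi(\langle X_0,u-1\rangle)$ of $N(\A)$ is generic, and it is trivial on $N'(\A)$.
For an irreducible generic representation $\pi_w$ of $G_w$, let $\calW(\pi_w)$ be its smooth Whittaker model with respect to $\psi_N$.
When the data are unramified, $W^0$ is the $K_w$-fixed element with $W^0(1)=1$.

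\subsection{Estimates}
We use the following standard bound.

\begin{lem}\label{lem:gauge}
Fix $b_i<\frac12(i(n-i)-n_i)$ for $1\le i\le n-1$.
Let $\pi_w$ be unitary and generic, and let $W\in\calW(\pi_w)$. Then
\[
|W(\tau\kappa)|\le\prod_i|\alpha_i(\tau)|_E^{b_i}\,\Phi_w(\alpha_i(\tau)),\qquad\tau\in T_w,\ \kappa\in K_w,
\]
for a bounded function $\Phi_w$ on $E_w$. It is compactly supported if $w$ is finite. It is rapidly decreasing if $w$ is archimedean, with bounds given by continuous seminorms of $W$.
If $W=W^0$ and the residue field is large enough, one can take for $\Phi_w$ the characteristic function of the ring of integers.
\end{lem}

\begin{proof}
Over each field factor of $E_w$, the representation $\pi_w$ is induced from discrete series twisted by $|\det|^{\lambda_j}$ with $|\lambda_j|<\frac12$ \cite{tadic,vogan}.
Counted with multiplicity, the $n$ exponents add up to zero. So the sum of any $i$ of them is at most $n_i/2$ in absolute value.
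The first assertions are now the bounds of \cite[\S2.6]{beuz1}; see also \cite[\S15.2]{wallach}.
The last one follows from Shintani's formula \cite{shintani}. Indeed, the irreducible representation of $GL_n(\mathbb C)$ whose highest weight is a sum of $r$ fundamental weights has dimension at most $2^{nr}$.
\end{proof}

Since $i(n-i)\ge20n_i$, we can and do choose the $b_i$ so that
\begin{equation}\label{eq:bi}
d(b_i-1)>i(n-i).
\end{equation}
Suppose that the central character of $\pi_w$ is trivial on $Z'_w$.
By the Iwasawa decomposition, the integral $\calI_w(W)$ of the introduction converges absolutely and is continuous in $W$. For almost all $w$, with residue field of order $q_w$, we have
\begin{equation}\label{eq:euler}
\calI_w(W^0)=1+O(q_w^{-2}).
\end{equation}

\subsection{Non-vanishing of the local integral}
For $s\in F_w^\times$ put $a_s=\diag(s^{2-2n},\dots,s^{-2},1)$, so that $\alpha_i(a_s)=s^{-2}$.

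\begin{theo}\label{thm:local}
Let $w$ be any place of $F$. Let $\pi_w$ be an irreducible unitary generic representation of $G_w$ whose central character is trivial on $Z'_w$.
Then $\calI_w$ is non-zero on $\calW(\pi_w)$.
\end{theo}

\begin{proof}
In this proof $|\cdot|$ denotes an absolute value satisfying the triangle inequality, or an associated norm.
Choose $W$ with $W(1)=1$, and $\Phi\in C_c^\infty(M_n(E_w))$.
For small $s$ define $W_s\in\calW(\pi_w)$ by
\[
W_s(g)=\psi_N(a_su_0a_s^{-1})^{-1}\int\Phi(Y)\,\psi(-s^{-1}\langle X,Y\rangle)\,W\big(g(1+sY)u_0a_s^{-1}\big)\,dY .
\]
We find the asymptotic behaviour of $\calI_w(W_s)$ as $s\to0$.

\emph{Step 1.}
For $h=u\tau\kappa\in N'_wT'_wK'_w$, let $\dl(h)$ be the norm of the strictly lower triangular part of $\kappa X\kappa^{-1}-s^2\tau^{-1}X_0\tau$.
Let $U\in M_n(E_w)$ be strictly upper triangular and put $U^\kappa=\kappa^{-1}U\kappa$.
In the integral defining $W_s(h)$, replace $1+sY$ by $(1+sU^\kappa)(1+sY)$.
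The Jacobian is $1$, and the only effect is to replace $\Phi(Y)$ by
\[
\Phi(Y+U^\kappa+sU^\kappa Y)\,\psi(-\langle X,U^\kappa Y\rangle)\,\psi\big(s^{-1}\langle s^2\tau^{-1}X_0\tau-\kappa X\kappa^{-1},U\rangle\big).
\]
Average over $U$ against a fixed test function.
The product of the test function and the first two factors stays in a bounded set of test functions of $U$.
Hence there is a $C$ such that, for all $A$,
\begin{equation}\label{eq:decay}
|W_s(h)|\ll_A\big(1+\dl(h)/|s|\big)^{-A}\int_{|Y|\le C}\big|W\big(h(1+sY)u_0a_s^{-1}\big)\big|\,dY .
\end{equation}
If $w$ is finite we even get $W_s(h)=0$ unless $\dl(h)\ll|s|$.
If $w$ is archimedean, $\int|W(hg)|\,dh$ has moderate growth in $g$ by Lemma \ref{lem:gauge}.
In both cases, for any fixed $c>0$, the set $\dl(h)>c$ contributes $O(|s|^A)$ to $\calI_w(W_s)$, for all $A$.

\emph{Step 2.}
Let $\dl(h)\le c$ with $c$ small.
The entries of height $\le-2$ of $\kappa X\kappa^{-1}$ define a section of a vector bundle on the compact manifold $B'_w\bsl G'_w$.
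By Proposition \ref{prop:rigid}, this section vanishes only at the standard flag, and its derivative there is injective.
So $\kappa=b(1+M_1)$, with $b$ in a compact subset of $B'_w$ and $M_1$ strictly lower triangular of norm $\ll\dl(h)$.
The entries of height $-1$ then give $s^2\alpha_i(\tau b)=1+O(\dl(h))$. Thus
\[
h\in Z'_wN'_w\,a_s(1+M),\qquad M\in\mathfrak m,\quad|M|\ll\dl(h),
\]
where $\mathfrak m$ is the space of lower triangular matrices over $F_w$ with last diagonal entry $0$.

Write $u_0^{-1}(1+M)(1+sY)u_0=u_1b_1$, with $u_1\in N_w$ and $b_1$ lower triangular, both close to $1$. Then
\begin{equation}\label{eq:near}
W\big(a_s(1+M)(1+sY)u_0a_s^{-1}\big)=\psi_N(a_su_0a_s^{-1})\,\psi(s^{-2}\langle X_0,u_1-1\rangle)\,W(a_sb_1a_s^{-1}),
\end{equation}
and $a_sb_1a_s^{-1}$ stays in a compact set.
So \eqref{eq:decay} gives $|W_s(h)|\ll_A(1+|M|/|s|)^{-A}$.

\emph{Step 3.}
Replace $M$ by $sM$ and let $s\to0$. Then $a_sb_1a_s^{-1}\to1$. By Taylor's formula,
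\[
s^{-2}\langle X_0,u_1-1\rangle=s^{-1}\langle X,M+Y\rangle+\mathsf q(M,Y)+O(s)
\]
for a quadratic form $\mathsf q$. We have $\langle X,M\rangle=0$, because $\tr_{E/F}X=0$.
By \eqref{eq:near}, $W_s(a_s(1+sM))$ tends to
\[
\Psi(M)=\int\Phi(Y)\,\psi(\mathsf q(M,Y))\,dY .
\]
Step 2 justifies dominated convergence. So $\calI_w(W_s)$, divided by a fixed power of $|s|$, tends to a positive multiple of $\int_{\mathfrak m}\Psi(M)\,dM$.

Write $\mathsf q(M,Y)=\mathsf q_1(M)+\langle\iota(M),Y\rangle+\mathsf q_2(Y)$ with $\iota$ linear.
Then $\Psi(M)=\psi(\mathsf q_1(M))\widehat{\Phi_1}(\iota(M))$, where $\Phi_1=\Phi\cdot(\psi\circ\mathsf q_2)$.
By Step 2, $\Psi$ tends to zero at infinity for every $\Phi$, so $\iota$ is injective.
Therefore $\int\Psi$ is the value at $\widehat{\Phi_1}$ of a non-zero tempered distribution.
The functions $\widehat{\Phi_1}$ are dense in the Schwartz space, so $\int\Psi\neq0$ for some $\Phi$.
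\end{proof}

\subsection{The test vectors}\label{ssec:test}
Let $v$ be a finite place, with ring of integers $\ogo$, maximal ideal $\pgo=(\varpi)$ and residue field of order $q$.
We call $v$ \emph{good} if
\begin{itemize}
\item[-] $v$ splits completely in $E$, and $\psi_v$ has conductor $\ogo$;
\item[-] $u_0$ is integral at $v$, and the $t_i$ are units at $v$;
\item[-] part 1 of Proposition \ref{prop:rigid} holds modulo $\pgo$, and the schemes of part 2, taken over $\ogo$, are equal to the section given by the standard flag.
\end{itemize}
The last condition involves finitely many schemes of finite type, so it holds for almost all $v$.
Hence there are infinitely many good places. Fix one. For $m\ge1$ put
\[
R=q^m,\qquad a=a_{\varpi^m},\qquad K(m)=1+\varpi^mM_n(\ogo)^d,\qquad K'(m)=K(m)\cap G'_v .
\]
The formula $\chi(1+Y)=\psi(\varpi^{-2m}\langle X,Y\rangle)$ defines a character of $K(m)$ that is trivial on $K'(m)$.
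For a $K_v$-fixed vector $\phi$ in a representation of $G_v$, we set
\[
\phi_m=\psi_N(au_0a^{-1})^{-1}\int_{K(m)}\chi(\kappa)^{-1}\,(\kappa u_0a^{-1})\cdot\phi\;d\kappa ,
\]
where $d\kappa$ has total mass $1$. It is a $\chi$-eigenvector of $K(m)$. We also set
\[
c_m=\vol\big(Z'_vN'_v\bsl Z'_vN'_v\,a\,K'(m)\big)\asymp R^{-\ell}.
\]

\begin{lem}\label{lem:support}
Let $1+\ugo$ be a normal subgroup of $B_v$ contained in $N_v$ and generated by root subgroups. Let $\xi\in M_n(E_v)$ be supported in height $-1$.
Let $f$ be a function on $G_v$ such that
\[
f((1+U)g\kappa)=\psi(\langle\xi,U\rangle)\chi(\kappa)f(g),\qquad U\in\ugo,\ \kappa\in K(m).
\]
If $f(u\tau\kappa)\ne0$ with $u\in N_v$, $\tau\in T_v$ and $\kappa\in K_v$, then
\[
(\kappa X\kappa^{-1})_{l,j}\equiv\varpi^{2m}(\tau^{-1}\xi\tau)_{l,j}\pmod{\pgo^m}
\]
for every position $(j,l)$ occurring in $\ugo$. This holds in each of the $d$ factors of $G_v$ separately.
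\end{lem}

\begin{proof}
For $U\in\ugo$ with entries in $\pgo^m$, evaluate $f(u\tau(1+U)\kappa)$ by moving $1+U$ to the left and to the right.
\end{proof}

\begin{lem}\label{lem:howe}
\begin{enumerate}
\item Let $W^0$ be the normalized Whittaker function of a generic unramified representation of $G_v$. Then $W^0_m(a)=1$.
If $Q\subset G$ is the stabilizer of $L_k\otimes E$, where $1\le k\le n-1$, then $W^0_m$ vanishes on $Q_vK(m)$ outside $Z_vN_v\,a\,K(m)$.
\item In any unitary representation of $G_v$ we have $\|\phi_m\|^2\ll R^{d(\nu-2D)}\|\phi\|^2$.
\end{enumerate}
\end{lem}

\begin{proof}
For $\kappa\in K(m)$ write $u_0^{-1}\kappa u_0=u_1b_1$, with $u_1\in N_v\cap K(m)$ and $b_1\in K(m)$ lower triangular.
Then $\chi(\kappa)=\psi_N(au_1a^{-1})$ and $ab_1a^{-1}\in K_v$. This gives $W_m^0(a)=1$.

Suppose that $W^0_m(\tau\kappa)\neq0$ with $\kappa\in Q(\ogo)$.
By Lemma \ref{lem:support}, in each factor the flag $V_i=\kappa^{-1}L_i$ satisfies $XV_i\subset V_{i+1}$ modulo $\pgo^m$.
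We have $V_k=L_k$, and the $t_i$ are units.
Induction upwards and downwards from $k$ gives $V_i\equiv L_i$ for all $i$.
So we may assume $\kappa\in K(m)$.
The congruences of height $-1$ then give $\alpha_i(\tau)\in\varpi^{-2m}(1+\pgo^m)$, which proves part 1.

Suppose that the representation is tempered. Let $P_1$ be the mirabolic subgroup of $G_v$.
By \cite{bernstein}, $\int_{N_v\bsl P_1}|W|^2$ is an invariant norm on the Whittaker model.
By part 1,
\[
\|W^0_m\|^2=\vol\big(N_v\bsl N_v\,a\,(K(m)\cap P_1)\big)=:r_m\asymp\big(R^{-2(D-\nu)}R^{-\nu}\big)^d ,
\]
and this number does not depend on the representation.
Let $f_m$ be the right $K_v$-invariant element of the Hecke algebra that acts by $\phi\mapsto\phi_m$.
The spherical function $r_m^{-1}f_m^**f_m$ acts on every tempered $W^0$ by the scalar $\|W^0\|^{-2}$.
The Satake transform is injective, so this function is independent of $m$. Part 2 follows.
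\end{proof}

\section{Global theory}\label{sec:global}
Let $\pi$ be as in Theorem \ref{thm:main}, let $v$ be a good place, and let $\phi\in\pi$ be $K_v$-fixed.
Its Whittaker function is $W^0\otimes W^v$ for a function $W^v$ on $G(\A^v)$. That of $\phi_m$ is $W_m=W^0_m\otimes W^v$.
We fix a small $\eps>0$.
Implied multiplicative constants may depend on $\phi$ and $\eps$, but not on $m$.
In exponents, $O(\eps)$ depends only on $n$ and $d$. The letter $A$ denotes an arbitrarily large number.

\subsection{Reduction theory}
For $x\in N'(\A)\tau K'$ with $\tau\in T'(\A)$, define $y_i(x)$ and $z_i(x)$ by
\[
y_i(x)=|\alpha_i(\tau)|_\A=R^{2-z_i(x)}.
\]
For a positive root $\beta=\alpha_i+\dots+\alpha_j$ put $y^\beta=y_i\cdots y_j$.

Fix a Siegel set $\Sgl$ with $G'(\A)=Z'(\A)G'(F)\Sgl$. By weak approximation we may assume that $x_v\in K'_v$ for $x\in\Sgl$.
Cutting the archimedean torus into cubes of fixed size, we write $\Sgl$ as a union of \emph{boxes} $\Sgl(\eta)$.
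Here $\eta$ is a positive real diagonal matrix, embedded diagonally at infinity, with $y_i(\eta)\gg1$.
We have $\Sgl(\eta)\subset\eta C_0$ for a fixed compact set $C_0$, and $\Sgl(\eta)$ has volume $\asymp\delta^{-1}$, where $\delta=\prod_{\beta>0}y^\beta(\eta)$.

\subsection{Constant terms}
Let $N_k\subset N$ be the group of matrices $1+U$ with $U$ supported in rows $\le k$ and columns $\ge k+1$.
Define $U_k\subset N_k$ in the same way, with columns $\ge k+2$.
These groups are abelian and normal in $B$.
For a normal subgroup $U$ of $N$, let $\phi_m^U(g)=\int_{U(F)\bsl U(\A)}\phi_m(ug)\,du$.

\begin{lem}\label{lem:const}
\begin{enumerate}
\item The function $\phi_m^{N_k}$ vanishes on $N(\A)G'(\A)$ for $1\le k\le n-1$.
\item If $x\in\Sgl$ and $y=\max_iy_i(x)\ge R^{2+\eps}$, then $\phi_m(x)\ll y^{-A}$.
\item If $x\in\Sgl$, $\max_iy_i(x)\ll R^3$ and $y_k(x)y_{k+1}(x)\gg R^{2+\eps}$, then $\phi_m(ux)-\phi_m^{U_k}(ux)\ll R^{-A}$ for all $u\in N(\A)$.
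\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $\phi_m^{N_k}$ is non-zero at a point whose $v$-component lies in $N_vT'_v\kappa$, with $\kappa\in K'_v$.
By Lemma \ref{lem:support}, $\kappa^{-1}L_k\otimes E$ is $X$-stable modulo $\pgo$. This is impossible at a good place.

Now let $U$ be $N_k$ or $U_k$, with lowest root $\beta$, and put $y=\max_iy_i(x)$.
We may take $u$ in a fixed compact set with $u_v\in N(\ogo)$.
Expand $\phi_m(\,\cdot\,ux)$ in a Fourier series on $U(F)\bsl U(\A)$.
As $\phi_m$ is $K(2m)$-invariant, the frequencies $\xi$ lie in $\pgo^{-2m}$ times a fixed lattice.
The non-zero ones have archimedean norm $\|\xi\|\gg R^{-2/[F:\Q]}$.
Integration by parts and the uniform moderate growth of $\phi$ bound the coefficient of $\xi$ by a constant times
\[
\big(\|\xi\|\,y^\beta(x)^{1/[F:\Q]}\big)^{-A}(Ry)^C,
\]
with $C$ independent of $A$.
Summing over $\xi\neq0$ gives $\phi_m(ux)-\phi_m^U(ux)\ll(y^\beta(x)/R^2)^{-A}(Ry)^C$ for all large $A$.
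This proves part 3. Together with part 1, it proves part 2.
\end{proof}

\subsection{Two $L^2$ estimates}
In this paragraph and the next, $\Sgl(\eta)$ is a box with $y_i=y_i(\eta)\ll R^3$ for all $i$, and $C$ is a fixed, sufficiently large, compact subset of $G(\A)$.
Let $\Gamma$ be the group of $F$-points of $G$ or of a standard parabolic subgroup.
For a function $\Theta$ on $\Gamma\bsl G(\A)$ with a unitary central character, let $\calM(\Theta)$ be the integral of $|\Theta|^2$ over the image of $\eta C$ in $Z(\A)\Gamma\bsl G(\A)$.

\begin{lem}\label{lem:bulkL2}
For $\Gamma=G(F)$ we have $\calM(\phi_m)\ll R^{d(\nu-2D)+\eps}$.
\end{lem}

\begin{proof}
If $\pi$ is cuspidal, this is part 2 of Lemma \ref{lem:howe}.
In general the exponents of $\phi$ are imaginary. By \cite[Lemma I.4.1]{moeWald}, $\phi$ is bounded on a Siegel set by the square root of the modulus character of $B$ times a power of the logarithm of the height.
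Let $\phi'$ be $\phi$ cut off, in a $K_v$-invariant way, at height $R^{C_1}$. Then $\|\phi'\|_2^2\ll R^\eps$.
If $C_1$ is large enough, then $\phi'_m=\phi_m$ on $\eta C$. Now apply Lemma \ref{lem:howe} to $\phi'$.
\end{proof}

For $11\le k\le n-11$, let $Q\subset G$ be the stabilizer of $L_k\otimes E$ and $L_{k+1}\otimes E$. Put
\[
\Theta_k(g)=\begin{cases}\phi_m^{U_k}(g)&\text{if }g_v\in Q_vK(m),\\0&\text{otherwise.}\end{cases}
\]

\begin{lem}\label{lem:cutL2}
Put $s_i=(1+\eps)\frac2{n_k}\min(i,k)\big(n-\max(i,k)\big)$. For $\Gamma=Q(F)$ we have
\[
\calM(\Theta_k)\ll R^{-d\ell}\prod_i(R^2/y_i)^{ds_i}.
\]
\end{lem}

\begin{proof}
For $g\in N(\A)\tau K$ put $H(g)=\prod_i(|\alpha_i(\tau)|_E/y_i^d)^{s_i}$.
Up to a constant factor, this is a power of $|(\tau_1\cdots\tau_k)^n/\det\tau^k|_E$.
So $H$ is left $Q(F)$-invariant. Moreover $H\asymp1$ on $\eta C$. We claim that
\begin{equation}\label{eq:unfold}
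\int_{Z(\A)Q(F)\bsl G(\A)}|\Theta_k|^2H=\int_{\substack{Z(\A)N(\A)\bsl G(\A)\\ g_v\in Q_vK(m)}}|W_m|^2H .
\end{equation}

For $i\le k<j$, let $N_{i,j}=N_iN_{i+1}\cdots N_j$, and let $\phi_{i,j}$ be the Fourier coefficient of $\phi_m$ along $(N_{i,j},\psi_N)$. Thus $\phi_{1,n-1}=W_m$.
The group $N_{k,k+1}/U_k$ is abelian. It is the product of a column of length $k$ and a row of length $n-k-1$.
Expand $\phi_m^{U_k}$ along it.
The characters that are non-trivial on both the column and the row, over each field factor of $E$, form the $Q(F)$-orbit of $\psi_N$.
The stabilizer of $\psi_N$ in the Levi subgroup is the product of $Z$ and of mirabolic subgroups of $GL_k$ and $GL_{n-k-1}$.
Next expand along the unipotent radical of one of these mirabolic subgroups, and continue as in \cite{shalika}. Each step passes from $\phi_{i,j}$ to $\phi_{i-1,j}$ or $\phi_{i,j+1}$.

At each step, a term outside the main orbit is left invariant under some $N_r$, in at least one factor $GL_n(F_v)$ of $G_v$.
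Suppose that such a term is non-zero at a point with $g_v\in Q_vK(m)$.
By Lemma \ref{lem:support}, the corresponding component of $X$ stabilizes a proper non-zero subspace modulo $\pgo$, and this subspace is contained in $L_k$ or contains $L_{k+1}$.
That is impossible, since $X$ raises top indices.
So only the main orbit contributes, and Parseval's identity at each step gives \eqref{eq:unfold}.

The right hand side of \eqref{eq:unfold} is the product of an integral at $v$ and an integral away from $v$.
By Lemma \ref{lem:howe}, the first is supported on $Z_vN_vaK(m)$, which has volume $\asymp R^{-d\ell}$. On this set $|W^0_m|=1$ and $|\alpha_i|_E=R^{2d}$.
The second converges by Lemma \ref{lem:gauge}, because $s_i>2n_i\ge n_i+1$.
\end{proof}

\subsection{Restriction to $G'$}

\begin{lem}\label{lem:restrict}
Let $\Theta$ be $\phi_m$ or $\Theta_k$. Then
\[
\int_{\Sgl(\eta)}|\Theta|^2\ll\Big(R^{n^2}\prod_{\beta>0}\max(1,y^\beta/R)\Big)^{d-1}\sum_\partial\calM(\partial\Theta),
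\]
where $\partial$ runs over a fixed finite subset of the enveloping algebra of $G(F_\infty)$.
\end{lem}

\begin{proof}
There is a fixed compact set $C'\subset G'(\A)$, with $C'_v=K'_v$, such that $\gamma\Sgl(\eta)\subset\eta C'$ for $\gg\delta$ integral elements $\gamma\in N'(F)$.
These translates have bounded overlap, so
\[
\int_{\Sgl(\eta)}|\Theta|^2\ll\delta^{-1}\int_{\eta C'}|\Theta|^2 .
\]
Let $\Omega$ be the product of $K(m)$ and a small fixed neighbourhood of $1$ in $G(\A^v)$.
Since $|\Theta|$ is $K(m)$-invariant, Sobolev's inequality gives
\[
|\Theta(x)|^2\ll R^{dn^2}\sum_\partial\int_{x\Omega}|\partial\Theta|^2 .
\]
For a given $g$, the set of $x\in G'(\A)$ with $g\in x\Omega$ has volume $\ll R^{-n^2}$. Hence
\[
\int_{\Sgl(\eta)}|\Theta|^2\ll\delta^{-1}R^{(d-1)n^2}\sum_\partial\int_{\eta C'\Omega}|\partial\Theta|^2 .
\]

It remains to bound the fibres of $\eta C'\Omega\to\Gamma\bsl G(\A)$.
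Two points of a fibre differ by some $\gamma\in GL_n(E)$ such that $\eta^{-1}\gamma\eta$ lies in a fixed compact set and $\gamma_v\in K'_vK(m)$.
There are $O(1)$ possibilities for each entry of $\gamma$ on or below the diagonal.
Write the entry at a root $\beta>0$ in a basis of $E$ that begins with $1$ and is integral, with unit discriminant, at $v$.
There are $O(y^\beta)$ possibilities for the first coordinate.
The other $d-1$ coordinates lie in $\pgo^m$, so there are $O(\max(1,y^\beta/R))$ possibilities for each.
The fibres therefore have $\ll\delta\prod_\beta\max(1,y^\beta/R)^{d-1}$ elements.

Passing to the quotient by $Z(\A)$ costs a bounded factor. Indeed, over each field factor of $E$, $|\det|$ varies by a bounded factor on $\eta C'\Omega$.
\end{proof}

Note that $\partial\Theta$ is the function $\Theta$ attached to $\partial\phi\in\pi$. So Lemmas \ref{lem:bulkL2} and \ref{lem:cutL2} apply to it.

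\section{The period}\label{sec:period}
We keep the notation of Section \ref{sec:global} and write $[G']=Z'(\A)G'(F)\bsl G'(\A)$.

\subsection{Removing the truncation}
We recall what we need from \cite{zydor}.
For our pair, the parabolic subgroups used there are the groups $P=\Res_{E/F}P'_E$, with $P'$ standard in $G'$.
The truncation $\Lambda^T\phi(x)$ is the sum of $\phi(x)$ and of a signed sum of constant terms $\phi_P(\gamma x)$, with $P\neq G$ and $\gamma\in G'(F)$.
A form is in $\calA(G)^{reg}$ if, for $P'$ maximal and for each exponent $\lambda$ along $P$, the linear form $\lambda+\rho_P-2\rho_{P'}$ is non-zero on the coweight attached to $P'$.
In that case $\calP(\phi)$ is the constant term of the polynomial exponential $T\mapsto\int\Lambda^T\phi$.
We normalize it by integrating over $[G']$. This differs from the normalization in \cite{zydor} by a positive constant.

Here $\rho_P-2\rho_{P'}$ restricts to $(d-2)\rho_{P'}$, and the exponents of $\pi$ are imaginary. So $\pi\subset\calA(G)^{reg}$.
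By part 1 of Lemma \ref{lem:const} we have $\Lambda^T\phi_m=\phi_m$ on $G'(\A)$. Hence
\begin{equation}\label{eq:noTrunc}
\calP(\phi_m)=\int_{[G']}\phi_m(x)\,dx ,
\end{equation}
and the integral converges absolutely by part 2 of the same lemma.

\subsection{The major arc}
We say that $i\in[1,n-2]$ is a \emph{cut} for $x$ if $z_i(x)+z_{i+1}(x)\le2-2\eps$, that is, if $y_i(x)y_{i+1}(x)\ge R^{2+2\eps}$.
Let $\calT\subset Z'(\A)B'(F)\bsl G'(\A)$ be the set of $x$ such that $z_i(x)>-\eps$ for all $i$ and every $i\in[1,n-2]$ is a cut.
On $\calT$ all the $y_i$ exceed $R^\eps$. By reduction theory, $\calT$ injects into $[G']$ when $m$ is large.

\begin{prop}\label{prop:major}
We have
\[
\lim_{m\to\infty}c_m^{-1}\int_\calT\phi_m=\int_{Z'(\A^v)N'(\A^v)\bsl G'(\A^v)}W^v(x)\,dx .
\]
\end{prop}

\begin{proof}
The derived group of $N$ is $U_1\cdots U_{n-2}$.
Applying part 3 of Lemma \ref{lem:const} repeatedly, we may replace $\phi_m$ on $\calT$ by $\phi_m^{[N,N]}$, with an error $O(R^{-A})$.
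This function is $\sum_{\xi\in E^{n-1}}W_\xi$, where $W_\xi$ is the Fourier coefficient of $\phi_m$ for the character $u\mapsto\psi(\tr_{E/F}\sum_i\xi_iu_{i,i+1})$.
Integration over $N'(F)\bsl N'(\A)$ leaves only the $\xi\in E_0^{n-1}$.

Suppose that $W_\xi(x)\ne0$, with $x_v\in N'_v\tau\kappa$.
By Lemma \ref{lem:support}, the flag $(\kappa^{-1}L_j)$ is a point of $\calY_{[1,n-2]}$ over $\ogo/\pgo^m$.
As $v$ is good, we may take $\kappa\in K'(m)$. The same lemma then gives
\begin{equation}\label{eq:cong}
\varpi^{2m}\alpha_i(\tau)\xi_i\equiv t_i\pmod{\pgo^m},\qquad1\le i\le n-1 .
\end{equation}
In particular $\xi_i\in E^\times$. So $\xi_i=\alpha_i(\gamma)t_i$ for a unique $\gamma\in T(F)/Z(F)$, and $W_\xi(x)=W_m(\gamma x)$.

Unfold the quotient by $T'(F)$. Up to $O(R^{-A})$, we find that $\int_\calT\phi_m$ is a sum of terms
\[
J_m(\gamma)=\int_{Z'(\A)N'(\A)\bsl G'(\A)}W_m(\gamma x)\,1_\calT(x)\,dx ,
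\]
over certain classes $\gamma\in T(F)/Z(F)T'(F)$, the trivial class among them.
By \eqref{eq:cong}, a class that contributes has a representative with all $\alpha_i(\gamma)$ units at $v$. We use such representatives.
Then $x_v$ is confined to one set $Z'_vN'_va\tau_0K'(m)$, with $\tau_0\in T'(\ogo)$. This set has volume $c_m$, and $|W^0_m(\gamma x_v)|\le1$ on it. So
\[
c_m^{-1}|J_m(\gamma)|\le J(\gamma):=\int_{Z'(\A^v)N'(\A^v)\bsl G'(\A^v)}|W^v(\gamma x)|\,dx .
\]
Let $\Phi=\prod_w\Phi_w$ be given by Lemma \ref{lem:gauge}. Then
\[
\sum_\gamma J(\gamma)\ll\prod_i\int_{F^\times\bsl\A^\times}|x|_\A^{db_i-i(n-i)}\sum_{\zeta\in E^\times}\Phi(\zeta x)\,d^\times x .
\]
The inner sum is $\ll|x|_\A^{-d}(1+|x|_\A)^{-A}$, so this is finite by \eqref{eq:bi}.

We may therefore pass to the limit term by term.
If the class of $\gamma$ is not trivial, some $\alpha_i(\gamma)$ is not in $F=E\cap F_v$. Then \eqref{eq:cong} has no solution for large $m$, and $J_m(\gamma)=0$.
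For $\gamma=1$, we have $W^0_m=1$ on $Z'_vN'_vaK'(m)$. For $x_v$ in this set and $x^v$ fixed, $z_i(x)\to0$, so $x\in\calT$ for large $m$.
Dominated convergence gives the stated limit.
\end{proof}

\subsection{The minor arcs}

\begin{prop}\label{prop:minor}
If $\eps$ is small enough, then $\int_{[G']\smallsetminus\calT}|\phi_m|=o(c_m)$.
\end{prop}

\begin{proof}
The points of $\Sgl$ with some $z_i\le-\eps$ contribute $O(R^{-A})$, by Lemma \ref{lem:const}.
The other points of $\Sgl$ lie in $O(m^{n-1})$ boxes.
Fix a box $\Sgl(\eta)$ containing such a point $x_0$ that is not in $\calT$.
Put $z_i=z_i(x_0)$, so that $-\eps<z_i<2+\eps$ for large $m$. Cuts will refer to $x_0$. At least one index is not a cut.
It suffices to show that
\[
J=\int_{\Sgl(\eta)}|\phi_m|
\]
is smaller than $R^{-\ell}$ by a fixed power of $R$.
Below, inequalities between exponents hold up to $O(\eps)$. In particular we may treat the $z_i$ as lying in the real interval $[0,2]$. Set
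\[
\Delta=\sum_ii(n-i)z_i,\qquad\mu=\sum_in_iz_i,\qquad\text{so that }\ \delta\asymp R^{2D-\Delta}.
\]

A positive root is an interval of simple roots. Attach it to an endpoint $i$ for which $n_i$ is largest.
At most $2n_i$ roots are attached to $i$. For each of them,
\[
\max(1,R/y^\beta)\ll R^{\max(0,z_i-1)}\le R^{z_i/2}.
\]
Hence $\prod_\beta\max(1,y^\beta/R)\ll\delta R^{\mu-\nu}$, and Lemma \ref{lem:restrict} becomes
\begin{equation}\label{eq:restr}
\int_{\Sgl(\eta)}|\Theta|^2\ll R^{(d-1)(\ell-\Delta+\mu+1)}\sum_\partial\calM(\partial\Theta).
\end{equation}
We will use the inequalities $1\le d-2$, $\ d-1\le2(d-2)$ and $d\le3(d-2)$.

\emph{Case 1: there is no cut in $[11,n-11]$.}
Apply the Cauchy--Schwarz inequality, \eqref{eq:restr} and Lemma \ref{lem:bulkL2}. We get $(R^\ell J)^2\ll R^{e}$, with
\begin{align*}
e&=-(d-2)\Delta+(d-1)(\mu+1)+(\nu+n-1)+d(2\nu+n-1)\\
&\le(d-2)\big(-\Delta+2\mu+7\nu+4n-2\big).
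\end{align*}
We have $2\mu\le4\Delta/n\le\Delta/10$.
The numbers $\lambda_k=k(n-k-1)/2$ satisfy $\lambda_{k-1}+\lambda_k\le k(n-k)$, and $z_k+z_{k+1}\ge2$ for $11\le k\le n-11$. So
\[
\Delta\ge\sum_{k=11}^{n-11}2\lambda_k=\frac{n(n-1)(n-2)}6-100(n-1)+670 .
\]
For $n=40$, nine tenths of the right hand side is $5985$, while $7\nu+4n-2=5618$. The difference increases with $n$. Thus $e\le-367$.

\emph{Case 2: there is a cut $k\in[11,n-11]$.}
Let $I$ be the set of cuts in $[2,n-3]$.
Let $P'\subset G'$ be the stabilizer of the $L_j$ with $j\in I\cup(I+1)$, and let $\nu'$ be the number of positive roots of its Levi subgroup.
On $\Sgl(\eta)$ we have $\phi_m=\phi_m^{U_i}+O(R^{-A})$ for each $i\in I$, by Lemma \ref{lem:const}.
If none of the $\phi_m^{U_i}(x)$, $i\in I$, vanishes, Lemma \ref{lem:support} shows that $(x_v^{-1}L_j)$ is a point of $\calY_I$ over $\ogo/\pgo^m$. This forces $x_v\in P'(\ogo)K'(m)$.

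Up to $O(R^{-A})$, therefore, $J$ is the integral of $|\Theta_k|$ over a subset of $\Sgl(\eta)$ of volume $\ll\delta^{-1}R^{\nu'-\nu}$.
Apply the Cauchy--Schwarz inequality, \eqref{eq:restr} and Lemma \ref{lem:cutL2}, where $s_i\le2i(n-i)/n_k$.
We get $(R^\ell J)^2\ll R^{e}$, with
\begin{equation}\label{eq:e2}
\begin{split}
e&=-(d-2)\Delta+(d-1)(\mu+1)+(\nu'+n-1)+2d\Delta/n_k\\
&\le(d-2)\big(-(1-6/n_k)\Delta+2\mu+\nu'+n+1\big).
\end{split}
\end{equation}

Suppose first that $I=[2,n-3]$.
Then $\nu'=2$, and we take $k=\lfloor n/2\rfloor$, so that $6/n_k\le\frac3{10}$.
The last bracket in \eqref{eq:e2} is at most
\[
n+3-\sum_in_i\big(\tfrac7{10}(n-n_i)-2\big)z_i .
\]
Every coefficient in the sum is at least $\frac7{10}n-4$. Some index is not a cut, so $\sum_iz_i\ge2$.
The bracket is thus at most $11-\frac25n\le-5$.

Suppose now that some $j\in[2,n-3]$ is not a cut.
We have $\nu'\le\sum2n_i$, summed over the $i\notin I\cup(I+1)$.
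The indices $1,2,n-2,n-1$ contribute at most $12$.
For each of the others, neither $i-1$ nor $i$ is a cut, so $z_{i-1}+2z_i+z_{i+1}\ge4$.
As $i\mapsto n_i$ is concave, this gives $\nu'\le12+2\mu$.
Since $n_k\ge11$, the bracket is at most
\[
n+13-\sum_if(n_i)z_i,\qquad f(r)=r\big(\tfrac5{11}(n-r)-4\big).
\]
The function $f$ is concave. It is positive for $1\le r\le n/2$, and $f(r)\ge f(2)$ for $2\le r\le n/2$.
We have $z_j+z_{j+1}\ge2$ and $n_j,n_{j+1}\ge2$. So the bracket is at most
\[
n+13-2f(2)=\frac{359-9n}{11}\le-\frac1{11}.
\]

In all cases $(R^\ell J)^2\ll R^{-1/11+O(\eps)}$, which proves the proposition.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:limit}]
Combine \eqref{eq:noTrunc} with Propositions \ref{prop:major} and \ref{prop:minor}.
The integral in Proposition \ref{prop:major} converges absolutely and factors over the places $w\ne v$. The product converges absolutely by \eqref{eq:euler}.
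\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose a good place $v$ at which $\pi$ is unramified.
By \eqref{eq:euler}, there is a finite set $S$ of places, containing the archimedean and ramified ones but not $v$, such that $\prod_{w\notin S\cup\{v\}}\calI_w(W^0)\ne0$.
For $w\in S$, Theorem \ref{thm:local} provides $W_w$ with $\calI_w(W_w)\ne0$. By continuity we may take it $K_w$-finite.
Let $\phi\in\pi$ be the form with Whittaker function $\prod_{w\in S}W_w\prod_{w\notin S}W^0$.
By Theorem \ref{thm:limit}, $\calP(\phi_m)\neq0$ for all large $m$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:products}]
Let $\mathcal V$ be the closed span. It contains the products of smooth vectors, so it is invariant under $GL_n(\A)$.
Let $\sigma$ be a cuspidal representation with central character $\omega_1\omega_2$.
By Theorem \ref{thm:main} for $\pi_1\otimes\pi_2\otimes\bar\sigma$, some product $\phi_1\phi_2$ has a non-zero projection $\varphi$ to $\sigma$.
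Choose a test function $f$ on $GL_n(\A)$ with $\sigma(f)\varphi\ne0$.

By \cite{js}, $\sigma$ is not nearly equivalent to another cuspidal representation, nor to a constituent of a representation induced from a cuspidal representation of a proper Levi subgroup.
Under these conditions, \cite[Theorem 1.1]{blzz} gives a Schwartz function $f'$ on $GL_n(\A)$ with two properties. First, $\sigma(f')=\sigma(f)$. Second, convolution with $f'$ maps the $L^2$-space with central character $\omega_1\omega_2$ into $\sigma$.

The convolution of $\phi_1\phi_2$ with $f'$ lies in $\mathcal V$, and it equals $\sigma(f)\varphi\ne0$.
As $\sigma$ is irreducible, $\mathcal V$ contains all its smooth vectors.
\end{proof}

\end{document}
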